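\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{atheorem}[subsection]{Theorem}
\newtheorem{adefinition}[subsection]{Definition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{aremark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
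\newcommand{\tG}{\widetilde G}
\newcommand{\tK}{\widetilde K}
\newcommand{\tX}{\widetilde X}
\newcommand{\tD}{\widetilde D}
\newcommand{\tT}{\widetilde{\mathbb T}}
\newcommand{\tm}{\widetilde{\mathfrak m}}
\newcommand{\trho}{\widetilde\rho}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fitt}{Fitt}

\begin{document}

\title[The generic part of the cohomology of $GL_n$]{On the generic part of the cohomology of $GL_n$ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Calegari and Geraghty conjectured that the non-Eisenstein mod $\ell$ cohomology of $GL_n$ lies in the same range of degrees $[q_0,q_0+l_0]$ as the cuspidal cohomology in characteristic $0$. We prove this at arbitrary level over totally real fields of degree $d\geq n+2$, when $n$ is even or divides $d$. The result applies to all large primes $\ell$ with two places of degree one, under a genericity assumption and a condition on the exterior square of the Galois representation. For the other odd $n$, we miss the conjectured range by fewer than $n$ degrees on each side. The proof turns a class in a forbidden degree into a congruence with Hilbert--Siegel cusp forms, and then into a point of a nonabelian Selmer variety which a suitable twist makes trivial.
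\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$, and let $n\geq 3$. A neat compact open subgroup $K\subset GL_n(\A_{F,f})$ defines an oriented manifold
\[
X_K=GL_n(F)\backslash GL_n(\A_F)/K\,SO(n)^d\,\R_{>0}
\]
of dimension $D-1=2q_0+l_0$, where
\[
D=d\,\frac{n(n+1)}2,\qquad q_0=d\Big\lfloor \frac{n^2}4\Big\rfloor,\qquad l_0=d\Big\lceil \frac n2\Big\rceil-1 .
\]
Cusp forms contribute to $H^i(X_K,\mathbb C)$ only for $q_0\leq i\leq q_0+l_0$, cf.~\cite{BW}.

Now let $\m$ be a system of Hecke eigenvalues in $H^i(X_K,\overline{\F}_\ell)$. Scholze \cite{Sch} attaches to it a semisimple representation $\rho_\m:G_F\to GL_n(\overline{\F}_\ell)$. Calegari and Geraghty \cite[Conjecture B]{CG} predict that $i$ still lies in $[q_0,q_0+l_0]$ if $\rho_\m$ is irreducible. This is one of the hypotheses of their extension of the Taylor--Wiles method, and it is the question which motivates the work of Caraiani and Scholze \cite{CS17}. They prove a version of it for compact unitary Shimura varieties, where $l_0=0$. In \cite{CS24} they treat certain non-compact Shimura varieties, and record the hope that the boundary of these might shed light on $GL_n$ itself.

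We use the boundary of Hilbert--Siegel varieties to prove the following theorem.

\begin{atheorem}\label{main}
Assume that $d\geq n+2$. Let $\ell>8nd$ be a prime which is unramified in $F$ and lies below at least two places of degree one. Let $K$ be any neat level, and let $\m$ be a system of Hecke eigenvalues occurring in $H^i(X_K,\overline{\F}_\ell)$. Suppose that $\rho_\m$ is irreducible and decomposed generic, and that $\wedge^2\rho_\m$ is irreducible or, more generally, not too odd.
\begin{enumerate}
\item If $n$ is even, or if $n$ divides $d$, then $q_0\leq i\leq q_0+l_0$.
\item Otherwise $q_0-\delta\leq i\leq q_0+l_0+\delta$, where $\delta<n$ is the remainder of $q_0$ modulo $n$.
\end{enumerate}
\end{atheorem}

\begin{aremark}
There is no condition on the level, not even at $\ell$. There is also no condition on $\rho_\m$ at the places above $\ell$, and $\m$ need not lift to characteristic $0$. For fixed $F$ and $n$, the theorem applies to a set of primes $\ell$ of positive density.
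\end{aremark}

\begin{aremark}
In case (1), take $K_\ell$ to be a torsion-free pro-$\ell$ group. By Nakayama's lemma, the complex computing completed homology at $\m$ is then represented by finite free modules over the Iwasawa algebra of $K_\ell$, placed in degrees $[q_0,q_0+l_0]$. So the same range holds with coefficients in any $\Z_\ell$-lattice with a continuous action of $K_\ell$, and the cohomology in degree $q_0$ is torsion-free. It also follows that some completed homology group at $\m$ has codimension at most $l_0$. This is one of the two inequalities predicted by Calegari and Emerton \cite{CE}.
\end{aremark}

\begin{aremark}
For $GL_2$ over a totally real field the problem concerns Hilbert modular varieties, and was studied by Dimitrov \cite{Dim} and Caraiani--Tamiozzo \cite{CT}. The closest earlier result that we know for a group without a Shimura variety is due to Gholami \cite{Gho}. It treats $GL_2$ over a CM field, for level prime to $\ell$ and eigensystems with large image coming from characteristic $0$. It also uses the boundary of a Shimura variety, but through Fontaine--Laffaille weights and congruence relations.
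\end{aremark}

\begin{aremark}
Theorem~\ref{main} falls short of the whole conjecture. We need at least two places above $\ell$, so the method says nothing about $F=\Q$. The condition on $\wedge^2\rho_\m$ excludes symplectic representations with totally odd multiplier. We do not know how to remove the error $\delta$ in (2).
\end{aremark}

\begin{aremark}
We rely on two recent preprints: the vanishing theorem of Yang and Zhu \cite{YZ}, and the local-global compatibility theorem of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}. Like the construction of $\rho_\m$, the proof also uses Arthur's classification for symplectic groups \cite{Art}. See \cite{AGIKMS} and \cite{HD} for the results on which that classification was conditional.
\end{aremark}

The two conditions on $\rho_\m$ are as follows. The first is the form of the genericity condition used in \cite{CS24}.

\begin{adefinition}\label{conditions}
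Let $\rho:G_F\to GL_n(\overline{\F}_\ell)$ be a continuous representation.
\begin{enumerate}
\item It is \emph{decomposed generic} if there is a prime $p\neq\ell$, completely split in $F$, with the following property. At each $v\mid p$, it is unramified, and the eigenvalues $\lambda_1,\ldots,\lambda_n$ of $\rho(\Frob_v)$ satisfy $\lambda_a/\lambda_b\neq p$ for $a\neq b$.
\item Put $s_0=1$ if $n$ is odd and $s_0=2$ if $n$ is even. We say that $\wedge^2\rho$ is \emph{not too odd} if each of its irreducible subquotients $W$ satisfies
\[
\sum_{v\mid\infty}\dim W^{c_v=1}\geq s_0\dim W .
\]
\end{enumerate}
\end{adefinition}

For $W=\wedge^2\rho_\m$ the sum in (2) is $d\lfloor (n-1)^2/4\rfloor$, and the inequality follows from $d\geq n+2$. In particular, (2) is automatic when $n=3$ and $\rho_\m$ is irreducible.

\textbf{The rough idea.} The cohomology of $X_K$ appears in the boundary cohomology of a Hilbert--Siegel variety, multiplied by the cohomology of a nilmanifold. By choosing the degree $j$ in the nilmanifold, one can move a given class to the middle degree. Generic middle degree cohomology is torsion-free and surjects onto the cohomology of the boundary, so the class becomes congruent to automorphic forms in characteristic $0$. This is the degree shifting argument of \cite{ACC}. We use it in the form based on ordinary parts, as developed by Caraiani and Newton \cite{CN}.

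In those papers the congruence is a source of information about $\rho_\m$. Here we ask whether it can exist at all. By Ribet's method \cite{Rib}, it produces a nontrivial Galois cocycle with values in the unipotent radical of the dual parabolic. Ordinarity imposes local conditions on this cocycle at $\ell$, and their total dimension is the same number $j$. A class of high degree needs only a small shift, and so meets strong local conditions. The expected dimension of the space of such cocycles turns out to be
\[
q_0+l_0+1-i ,
\]
which is at most $0$ exactly in the forbidden degrees $i>q_0+l_0$. Of course, a Selmer group may be larger than expected. But the cohomology of $X_K$ does not change when we twist by a character of the determinant, whereas the Selmer group does. We construct a twist for which the expected dimension is the true one.

\textbf{The precise ideas.} The obvious choice is the Siegel parabolic of $Sp_{2n}$. Its dual unipotent radical has the two layers $\rho_\m$ and $\wedge^2\rho_\m$, and in general one cannot choose local conditions which are small enough on both and still have the required total dimension. We use instead the Levi subgroup $GL_n\times Sp_{2k}$ of $Sp_{2(n+k)}$, with $k$ large. On $Sp_{2k}$ we put a symmetric power $\sigma$ of an ordinary elliptic curve. Up to twist, the two layers become
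\[
W_1=\rho_\m\otimes\sigma,\qquad W_2=\wedge^2\rho_\m .
\]
At each place above $\ell$ we can insert $\rho_\m$ anywhere among the $2k+1$ characters of $\sigma$. This lets us vary $j$ in steps of size $n$ while keeping the local conditions on $W_2$ very small. The units of $F$ spread any class over $d-1$ consecutive degrees, so these steps are fine enough. This is the content of Section~\ref{boundary}.

The price is that $W_1$ may now have a nonzero Selmer group for every twist. Its classes must be ruled out by the cup product, which obstructs them in $H^2(W_2)$. So we have to study a Selmer variety, in the sense of Kim \cite{Kim}, cut out by quadrics. In Section~\ref{selmer} we show that generic local conditions at a bounded number of auxiliary primes reduce this variety to a point. This is a nonabelian version of the way Mazur and Rubin \cite{MR} shrink Selmer groups by twisting. The auxiliary primes have trivial Frobenius, as in \cite{HR}, which is why no large image assumption is needed.

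In Section~\ref{congruences} we realize these local conditions by a character with values in $\overline{\F}_\ell[T]/(T^{\ell^m})$. The congruence persists over this ring. Using the generalized matrix algebras of Bella\"iche and Chenevier \cite{BC09}, and Fitting ideals as in \cite{Wil}, we obtain from it a module of length at least $\ell^m$. The triviality of the Selmer variety bounds this length independently of $m$.

\textbf{Notation and conventions.} We write $\F=\overline{\F}_\ell$ and fix an isomorphism $\overline{\Q}_\ell\cong\mathbb C$. Frobenius elements are geometric and correspond to uniformizers. The cyclotomic character, and its reduction, are denoted by $\varepsilon$. For $v\mid\infty$, $c_v$ is a complex conjugation, and for $v\mid\ell$ we put $f_v=[F_v:\Q_\ell]$. If $S$ is a finite set of finite places, $G_{F,S}$ is the Galois group of the maximal extension unramified outside $S$ and $\infty$. We identify two systems of Hecke eigenvalues for $GL_n$ if they agree at almost all places. The assumptions of Theorem~\ref{main} on $F$ and $\ell$ are in force throughout.

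\section{The boundary of Hilbert--Siegel varieties}\label{boundary}

In this section we move classes from $X_K$ into the boundary cohomology of a Hilbert--Siegel variety. We also describe the Galois representations attached to the ordinary part of its rational cohomology.

\subsection{Recollections}

The group $\pi_0=(O(n)/SO(n))^d$ acts on $X_K$, and we put $X'_K=X_K/\pi_0$. If $\chi$ is a Hecke character of finite order and $K_\chi\subset K$ is the kernel of $\chi\circ\det$, then the covering $X_{K_\chi}\to X_K$ is trivial. Pullback followed by multiplication by the function $\chi\circ\det$ is therefore injective on cohomology. We call this operation \emph{twisting by $\chi$}.

For a neat level $\tK\subset Sp_{2r}(\A_{F,f})$, let $\tX_{\tK}$ be the locally symmetric space of $Sp_{2r}/F$. It is a complex manifold of dimension $\tD=dr(r+1)/2$.

\begin{thm}\label{known}
Let $\m$ occur in $H^*(X_K,\F)$.
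\begin{enumerate}
\item \textup{(\cite{Sch})} There is a continuous semisimple $\rho_\m:G_F\to GL_n(\F)$ such that, at almost all $v$, the characteristic polynomial of $\Frob_v$ is
\[
\sum_a(-1)^aq_v^{a(a-1)/2}T_{v,a}X^{n-a}.
\]
Similarly, an eigensystem in $H^*(\tX_{\tK},\F)$ has a Galois representation of dimension $2r+1$, matching its Satake parameters in $SO_{2r+1}$.
\item \textup{(\cite{CLH})} The multiplicities of $1$ and $-1$ as eigenvalues of $\rho_\m(c_v)$ differ by at most one.
\item \textup{(\cite[\S4]{NT})} If $\rho_\m$ is irreducible, then $H^*_c(X_K,\F)_\m\cong H^*(X_K,\F)_\m$.
\end{enumerate}
\end{thm}

These results are usually stated for $X'_K$. They carry over to $X_K$ by twisting with quadratic characters.

\begin{thm}[{\cite[Theorem 1.5]{YZ}}]\label{vanishing}
Let $\ell>2r$. Let $p\neq\ell$ be an odd prime which splits completely in $F$, with $\tK$ equal to $Sp_{2r}(\cO_v)$ at all $v\mid p$. Let $\tm$ be an eigensystem such that no root of $SO_{2r+1}$ takes the value $p$ on its Satake parameter at any $v\mid p$. Then $H^i(\tX_{\tK},\F)_{\tm}=0$ for $i<\tD$, and $H^i_c(\tX_{\tK},\F)_{\tm}=0$ for $i>\tD$.
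\end{thm}

The theorem in \cite{YZ} concerns Shimura varieties of abelian type, with $\ell$ larger than the Coxeter number. We apply it to the group of symplectic similitudes with rational multiplier. At principal level, $\tX_{\tK}$ is a connected component of its Shimura variety, preserved by the Hecke operators of $Sp_{2r}$. Genericity depends only on the values of the roots. Other levels follow by Hochschild--Serre and Poincar\'e duality.

\subsection{The contribution of the units}

A homomorphism $\xi:K\to\F_\ell$ defines a cyclic covering of $X_K$, and thus a class $\theta\in H^1(X_K,\F_\ell)$.

\begin{lemma}\label{units}
Let $i_1$ be the largest degree in which $\m$ occurs, over all levels. There are a level $K=K_\ell K^\ell$ and a homomorphism $\xi:K^\ell\to\F_\ell$ such that
\[
\big(\theta\cup H^{i-1}(X_K,\F)\big)_\m\neq 0\qquad\text{for } i_1-d+2\leq i\leq i_1 .
\]
We may take $K_\ell$ to be the principal congruence subgroup of some level $\ell^c$ with $c\geq1$, and $K^\ell$ to lie in the principal congruence subgroup of level $3$.
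\end{lemma}

\begin{proof}
If $K_2$ is normal in $K_1$, then $H^{i_1}(X_{K_1},\F)_\m$ is the space of coinvariants of $H^{i_1}(X_{K_2},\F)_\m$, by maximality of $i_1$. So $\m$ occurs in degree $i_1$ at every small enough level. Start with such a principal congruence subgroup $K_0$, of level divisible by $3\ell$. Choose a totally positive unit $u\neq1$ in $K_0$. By Kummer theory and Chebotarev, there is a place $w$ prime to the level, modulo which $u$ has order divisible by $\ell$. Let $K\subset K_0$ be defined by $\det g\in\langle u\rangle$ modulo $w$, and let $\xi$ come from a surjection of this cyclic group onto $\F_\ell$.

Let $\mathcal U\cong\Z^{d-1}$ be the group of totally positive units in $\det K$. The determinant maps $X_K$ to the compact group $F^\times\backslash\A_F^\times/\R_{>0}\det K$. The identity component $\mathbf S$ of this group is a torus with fundamental group $\mathcal U$. Pulling back translation invariant classes gives a class $\theta_a\in H^1(X_K,\F)$ for each $a\in\Hom(\mathcal U,\F)$. Cup product with $\theta_a$ commutes with the Hecke operators, and $\theta=\theta_a$ for some $a\neq0$.

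The scalar matrices with entry in $\det K$ lie in $K$. So $\mathbf S$ acts on $X_K$ by central translations, and $\det(sx)=s^n\det(x)$. This action gives anticommuting derivations $\iota_{u'}$ of degree $-1$ on cohomology, for $u'\in\mathcal U$. They commute with the Hecke operators and satisfy $\iota_{u'}\theta_a=n\,a(u')$. As $\ell\nmid n$, these are the relations of a nondegenerate Clifford algebra. Hence $H^*(X_K,\F)_\m$ is a free graded module over $\wedge^*\Hom(\mathcal U,\F)$. It has a generator in degree $i_1-d+1$, and the lemma follows.
\end{proof}

\subsection{Ordinary parts}\label{ordinary}

Fix $k\geq1$, and put $r=n+k$ and $\tG=Sp_{2r}$. Let $P=MN$ be the standard parabolic with Levi subgroup $M=GL_n\times Sp_{2k}$, and let $L=GL_n\times GL_1^k\subset M$. Write a cocharacter of the centre of $L$ as $\lambda=(a;b_1,\ldots,b_k)$.

For each $v\mid\ell$, choose a uniformizer $\varpi_v$ and an integer $t_v\in[0,2k+1]$. Let $C_v$ be the open chamber on which $b_1>\dots>b_k>0$, and on which $t_v$ of the numbers
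\[
b_1,\ldots,b_k,0,-b_k,\ldots,-b_1
\]
are smaller than $a$ and the others are larger. Let $U_v$ be generated by the root groups that are positive on $C_v$, so that $LU_v$ is a parabolic subgroup. Counting roots in $N$ gives
\begin{equation}\label{defj}
j:=\sum_{v\mid\ell}f_v\dim(U_v\cap N)=n\sum_{v\mid\ell}f_vt_v+\binom n2\sum_{t_v>k}f_v .
\end{equation}

Let $K$ and $\xi$ be as in Lemma~\ref{units}; we allow $K^\ell$ to be shrunk. Let $K'\subset Sp_{2k}(\A_{F,f})$ be a level whose component at $\ell$ is upper unipotent modulo $\ell^c$, and which is principal of level divisible by $3$ away from $\ell$. Write $Y_{K'}$ for the corresponding locally symmetric space. Choose an ideal $\n$ prime to $\ell$ such that $\ker\xi$ and $K'^{\ell}$ contain the principal congruence subgroups of level $\n$. Define $\tK\subset\tG(\widehat{\cO}_F)$ by the conditions
\[
g\in (K^\ell\times K'^{\ell})N \pmod{\n},\qquad g_v\in U_v\pmod{\ell^c}\quad(v\mid\ell).
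\]
This group is neat, and $\xi$ extends to it. We again write $\theta$ for the resulting class.

For $\lambda\in\overline{C}_v$, put $U_{v,\lambda}=[\tK_v\lambda(\varpi_v)\tK_v]$. By the Iwahori factorization, $U_{v,\lambda}U_{v,\lambda'}=U_{v,\lambda+\lambda'}$. Let $\tT$ be the commutative algebra generated by these operators and the spherical Hecke operators away from $\n\ell$. Write $U'_{v,b}$ for the analogous operators on $Y_{K'}$. A superscript $\mathrm{ord}$ denotes the summand on which they are all invertible. Finally, $\langle\varpi_v\rangle$ denotes central translation by $\varpi_v$ on $X'_K$.

\begin{prop}\label{shift}
Let $\partial_P$ be the stratum of the Borel--Serre boundary of $\tX_{\tK}$ attached to $P$. As a graded module over $\tT$ and $\theta$, the space $H^*(\partial_P,\F)$ has a subquotient isomorphic to
\[
\big(H^*(X'_K,\F)\otimes H^*(Y_{K'},\F)^{\mathrm{ord}}\big)[-j].
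\]
The spherical operators act on it through the unnormalized Satake transform. The operator $U_{v,(a;b)}$ acts as $\langle\varpi_v\rangle^a\otimes U'_{v,b}$, times a constant in $\F_\ell^\times$ which is independent of $K^\ell$.
\end{prop}

\begin{proof}
This is a variant of the computations in \cite[\S5]{ACC} and \cite[\S2]{CN}. We work at all places above $\ell$ at once. Write $\tK_\ell=U_0L_c\overline U_c$ for the Iwahori factorization. The letters $t,t'$ denote products of elements $\lambda(\varpi_v)$ with $\lambda\in\overline C_v$.

The cohomology of $\partial_P$ is a direct sum indexed by $P(\A_{F,f})\backslash\tG(\A_{F,f})/\tK$. The spherical operators and $\theta$ respect this decomposition. We claim that the summand of the identity coset is a subquotient for the operators $U_t=[\tK t\tK]$. It suffices to check that a coset which leaves the identity coset under right multiplication by $\tK t\tK$ cannot return under multiplication by $\tK t'\tK$.

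We have $P\tK_\ell=P(\overline N\cap\tK_\ell)$. Using the Iwahori factorization, we can write the two cosets in question as $P\bar nt\tK_\ell$ and $P\bar ntt'\tK_\ell$, with the same $\bar n\in\overline N\cap\tK_\ell$. Now $\bar nt\in P\tK_\ell$ if and only if the $U_0$-component of $\bar n$ lies in $tU_0t^{-1}$. This condition for $tt'$ implies the condition for $t$, which proves the claim. The same criterion shows that $U_t$ acts on the subquotient as $[K_PtK_P]$, where $K_P=\tK_\ell\cap P$.

Let $\Pi$ be the complex of smooth $M(F\otimes\Q_\ell)$-representations which computes the completed cohomology of $X'_K\times Y_{K'}$ with coefficients in $\F$. Inflate it to $P$. A nilmanifold has trivial completed cohomology, so the identity summand is $H^*(K_P,\Pi)$. Take $t$ strictly dominant. Shrinking the $\overline U$-part of the level changes nothing once $U_t$ is inverted, since a power of $U_t$ maps the deeper level back to the original one. Hence
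\[
H^*(K_P,\Pi)[U_t^{-1}]=H^*\big(L_c(U_0\cap P),\Pi\big)[U_t^{-1}].
\]

We apply Hochschild--Serre to the normal subgroup $U_0\cap N$, a Poincar\'e duality group of dimension $j$. On $H^b(U_0\cap N,\F_\ell)$, the operator $U_t$ is conjugation followed by corestriction from $t(U_0\cap N)t^{-1}$. Corestriction in degree $b$ is dual to restriction in degree $j-b$. So $U_t$ is nilpotent for $b<j$, and is a nonzero scalar on the line $H^j$. The pro-$\ell$ group $L_c(U_0\cap M)$ acts trivially on this line. We obtain
\[
H^{*-j}\big(L_c(U_0\cap M),\Pi\big)[U_t^{-1}],
\]
which is the stated space, by the same independence of the level for $M$. All these identifications commute with $\theta$, because $\xi$ is a character of the level away from $\ell$.
\end{proof}

\subsection{Galois representations in characteristic $0$}

Fix a primitive $\ell$-th root of unity $\zeta_\ell$. If $B$ is a $\Z_\ell[\zeta_\ell]$-algebra, let $B(\xi)$ be the local system defined by the character $\zeta_\ell^{\xi}$ of $\tK$. For $v\mid\ell$, choose $\gamma_v$ in the Weil group of $F_v$ corresponding to $\varpi_v$.

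Consider the symbols $\beta\in\{\pm a,\pm b_1,\ldots,\pm b_k,0\}$. Give $\pm a$ multiplicity $n$ and the others multiplicity $1$. Let $\lambda_\beta$ be the corresponding signed basis vector, with $\lambda_0=0$. List the symbols in decreasing order on $C_v$, and hand out the integers $r,r-1,\ldots,-r$ to them in this order, according to multiplicity. Let $h_v(\beta)$ be the sum of the integers received by $\beta$. Note that $h_v(a)>0$ if $t_v>k$, and $h_v(a)<0$ otherwise.

\begin{prop}\label{charzero}
Let $f$ be a system of eigenvalues of $\tT$ in $H^*(\tX_{\tK},\overline{\Q}_\ell(\xi))$. Assume that the eigenvalues $u_v(\lambda)$ of all $U_{v,\lambda}$ are units, and extend $u_v$ multiplicatively to all $\lambda$. There is a continuous semisimple representation $\trho_f:G_F\to O_{2r+1}(\overline{\Q}_\ell)$, unramified outside $\n\ell$ and matching the Satake parameters of $f$, with the following properties.
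\begin{enumerate}
\item For $v\mid\ell$, the restriction $\trho_f|_{G_{F_v}}$ has a filtration with graded pieces $\gr_\beta$, in the above order, beginning with the subrepresentation. The dimension of $\gr_\beta$ is the multiplicity of $\beta$. Its determinant is $\varepsilon^{h_v(\beta)}$ times a potentially unramified character with value $u_v(\lambda_\beta)$ at $\gamma_v$.
\item If $f$ occurs in the Eisenstein part of the cohomology, then $\trho_f$ has a nonzero summand of the form $\rho'\oplus\rho'^\vee$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite{Fra} and \cite{FS}, the cohomology is the direct sum of its cuspidal and Eisenstein parts. Moreover, $f$ occurs in an irreducible subquotient $\pi$ of a representation induced from a cuspidal automorphic representation of a Levi subgroup. This Levi subgroup is proper in the Eisenstein case, and $\pi$ has the infinitesimal character of the trivial representation.

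Apply \cite{Art} to the symplectic factor of the Levi subgroup. We find that $\pi$ transfers to an isobaric representation of $GL_{2r+1}$ with infinitesimal character $(r,\ldots,-r)$. Each cuspidal summand is regular algebraic up to twist, so it has a Galois representation by \cite{HLTT} and \cite{Sch}. Let $\trho_f$ be the sum of these. Each general linear factor of the Levi subgroup contributes a summand and its dual, which gives (2). The self-dual cuspidal summands have orthogonal Galois representations by \cite[Corollary 1.3]{BC11}. The other summands come in dual pairs, so $\trho_f$ is orthogonal.

The main theorem of \cite{AHTW} states that the Galois representation of a regular algebraic cuspidal representation over a CM field is de Rham at $v\mid\ell$, with the expected Hodge--Tate weights. It also states that local-global compatibility holds at $v$ up to semisimplification. We apply this after base change to a CM quadratic extension of $F$, split above $\ell$, over which all summands stay cuspidal. So $\trho_f|_{G_{F_v}}$ has Hodge--Tate weights $-r,\ldots,r$ at each embedding. Its semisimplified Weil group representation is the infinitesimal parameter of $\pi_v$. Here we use that infinitesimal parameters are constant on Arthur packets and compatible with parabolic induction, cf.~\cite{Moe} and \cite{Mou}.

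Let $\delta_v$ be the modulus character of $LU_v$. By Jacquet's lemma, $\pi_v$ embeds in the normalized induction of a representation of $L(F_v)$ on which $\lambda(\varpi_v)$ acts as $\delta_v^{1/2}(\lambda(\varpi_v))u_v(\lambda)$. So its infinitesimal parameter is a sum $\bigoplus_\beta\phi_\beta$, with
\[
\det\phi_\beta(\gamma_v)=q_v^{-h_v(\beta)}u_v(\lambda_\beta).
\]
Take an initial segment of the list of symbols, of total multiplicity $m$. As the $u_v(\lambda_\beta)$ are units, the sum of its slopes is the sum of the $m$ smallest Hodge--Tate weights. The Newton polygon lies above the Hodge polygon, so these are the $m$ smallest slopes, and the two polygons touch at $m$. This point is a vertex of the Hodge polygon, hence also of the Newton polygon. The sum of the corresponding slope spaces in $D_{\mathrm{pst}}$ is thus stable under Frobenius, monodromy and the Galois action. It is weakly admissible, with the $m$ smallest Hodge--Tate weights. This gives (1).
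\end{proof}

\section{Selmer varieties}\label{selmer}

This section concerns only Galois cohomology. We show that a two-step nilpotent Selmer variety of expected dimension at most $0$ can be made trivial.

\subsection{Unipotent cocycles}\label{cocycles}

Let $S$ be a finite set of finite places containing those above $\ell$. Let $\h=\h_1\oplus\h_2$ be a finite-dimensional graded Lie algebra over $\F$, with a continuous graded action of $G_{F,S}$. Let $H$ be the unipotent group with underlying space $\h$ and group law $x*y=x+y+\frac12[x,y]$. Let $\cF/F$ be a finite Galois extension which contains $\mu_\ell$ and over which the action is trivial.

Call $\gamma\in G_F$ a \emph{homothety} if it acts trivially on $\mu_\ell$, and by $\zeta^i$ on $\h_i$, for some $\zeta\in\F^\times$ of order at least $5$. We make two assumptions.
\begin{enumerate}
\item[(a)] There is a homothety $\gamma_0$ whose image in $\Gal(\cF/F)$ is central.
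\item[(b)] For each $v\in S$, the group $G_{F_v}$ contains a homothety.
\end{enumerate}

Let $B$ be an $\F$-algebra. A cocycle is a locally constant map $x=(x_1,x_2):G_F\to H(B)$ with $x(gg')=x(g)*g\,x(g')$. It is \emph{normalized} if $x(\gamma_0)=0$. If $\gamma$ has no fixed vector in $\h$, then every cocycle is equivalent to a unique one vanishing at $\gamma$. A normalized cocycle which vanishes on $G_\cF$ is zero, since then $x(g)=x(g\gamma_0)=x(\gamma_0g)=\gamma_0x(g)$.

\begin{lemma}\label{scheme}
Let $Q$ be a finite set of places. The normalized cocycles of $G_{F,S\cup Q}$ form a closed subscheme
\[
Z_Q\subset H^1(G_{F,S\cup Q},\h_1)\times H^1(G_{F,S\cup Q},\h_2).
\]
Give the two factors weights $1$ and $2$. Then $Z_Q$ is defined by equations of weight $2$, and the coordinates of $x_i(g)$ are polynomials of weight $i$. The dimension of the ambient space is bounded in terms of $\h$, $S$ and $|Q|$.
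\end{lemma}

\begin{proof}
The cocycle condition says that $dx_1=0$ and $dx_2=-\frac12[x_1\cup x_1]$. Normalized cocycles with values in $\h_i$ are the same as cohomology classes. The second equation is solvable if and only if the class of $[x_1\cup x_1]$ vanishes, which is a quadratic condition. A linear section of $d$ on normalized cochains then gives a solution which is quadratic in $x_1$. Any other solution differs from it by a normalized cocycle. Finally, each place of $Q$ increases $\dim H^1$ by at most $\dim\h$.
\end{proof}

Now fix a graded $G_{F_v}$-stable subalgebra $\h_v\subset\h$ for each $v\mid\ell$, and put
\[
e(\h)=\sum_{v\mid\ell}f_v\dim\h_v-\sum_{v\mid\infty}\dim\h^{c_v=1}.
\]
From now on, all sets $Q$ consist of places outside $S$ which split completely in $\cF$. For $w\in Q$, we fix a decomposition group, a Frobenius lift $\phi_w$, and a lift $\tau_w$ of a generator of tame inertia. For $\alpha\in\F^Q$, let $Z_{Q,\alpha}\subset Z_Q$ be defined by the following local conditions.
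\begin{itemize}
\item For $v\mid\ell$, $x|_{G_{F_v}}$ is equivalent to a cocycle with values in $\h_v$.
\item For $w\in Q$, we have $x(\tau_w)=\alpha_w\,x(\phi_w)$.
\end{itemize}
To test the first condition, one passes to the equivalent cocycle which vanishes at a homothety in $G_{F_v}$. So both conditions are given by homogeneous equations of weight at most $2$.

\subsection{Generic local conditions}

\begin{prop}\label{generic}
Assume $e(\h)\leq0$. Let $(Q_0,\alpha_0)$ be such that $x(G_\cF)$ spans $\h$ for every nonzero $x\in Z_{Q_0,\alpha_0}(\F)$. Then there is a set $Q_1$, disjoint from $Q_0$, with the following property. For every $Q\supset Q_1$ disjoint from $Q_0$, and all $\alpha$ in a dense open subset of $\F^Q$,
\[
Z_{Q_0\cup Q,(\alpha_0,\alpha)}(\F)=\{0\}.
\]
The size of $Q_1$ is bounded in terms of $\h$, $S$ and $|Q_0|$, independently of $\cF$.
\end{prop}

\begin{proof}
Let $x\in Z_{Q_0,\alpha_0}(\F)$ be nonzero. Let $\h_x$ be $\h$ with $g$ acting as $\mathrm{Ad}(x(g))\circ g$. The tangent space of $Z_{Q_0}$ at $x$ is $H^1(G_{F,S\cup Q_0},\h_x)$. The tangent space of $Z_{Q_0,\alpha_0}$ is a Selmer group $\Sel_x$ inside it, with local conditions $\cL_v$ which we now describe.

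By (b), every subquotient of $\h_x$ has vanishing $H^0$ and $H^2$ at each $v\in S$. So $H^1(F_v,\h_x)=0$ for $v\in S$ prime to $\ell$. For $v\mid\ell$, $\cL_v$ is the $H^1$ of the corresponding twist of $\h_v$, and has dimension $f_v\dim\h_v$. For $w\in Q_0$, the homomorphisms $G_{F_w}\to H$ satisfying the local condition are freely parametrized by the image of $\phi_w$, and the condition is stable under conjugation. So $\dim\cL_w=\dim H^0(F_w,\h_x)$. Let $\Sel_x^\perp\subset H^1(G_{F,S\cup Q_0},\h_x^*(1))$ be the dual Selmer group. The Greenberg--Wiles formula gives
\begin{equation}\label{GW}
\dim\Sel_x-\dim\Sel_x^\perp=e(\h).
\end{equation}

Let $y$ be a nonzero normalized cocycle with values in $\h_x^*(1)$. We claim that
\[
b_g(x,y):=\langle x(g),y(g)\rangle
\]
is nonzero for some $g\in G_\cF$. The pair $(y,x)$ is a normalized cocycle with values in $\h^*(1)\rtimes H$. This group is again two-step nilpotent, with Lie algebra $\h\oplus\h^*(1)$. In these coordinates the value of the pair at $g$ is
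\[
x(g)+y(g)+\tfrac12[y(g),x(g)].
\]
The evaluation quadratic form takes the value $b_g(x,y)$ on this vector. The image of $G_\cF$ is a subgroup, so it is closed under addition, as $\ell$ is odd. Suppose that all $b_g(x,y)$ vanish. Then the $\F$-span $\mathfrak s$ of this image is totally isotropic.

The space $\mathfrak s$ is stable under $\gamma_0$, which has no common eigenvalue on $\h$ and $\h^*(1)$. So $\mathfrak s$ is the direct sum of its projections to these two spaces. The first projection is $\h$ by hypothesis. By isotropy, the second is zero. Thus $y$ vanishes on $G_\cF$. Applying the remark before Lemma~\ref{scheme} first to the image of $y$ in $\h_2^*(1)$, and then to $y$ with values in $\h_1^*(1)$, we get $y=0$. This proves the claim.

The proof of Lemma~\ref{scheme} also applies to $\h^*(1)\rtimes H$, with $\h_1\oplus\h_2^*(1)$ in degree $1$. So the $b_g$ are polynomials of degree at most $3$ in a bounded number of variables. A bounded number of them span all the others. All the cocycles in question factor through one finite quotient of $G_F$. By Chebotarev, there is thus a set $Q_1$ of bounded size such that, for every nonzero $x$, the map
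\begin{equation}\label{inj}
\Sel_x^\perp\to\F^{Q_1},\qquad y\mapsto\big(b_{\phi_w}(x,y)\big)_{w\in Q_1},
\end{equation}
is injective.

Let $Q\supset Q_1$, and let $\cZ\subset\A^Q\times Z_{Q_0\cup Q}$ be the family with fibres $Z_{Q_0\cup Q,(\alpha_0,\alpha)}$. Its fibre over $\alpha=0$ is $Z_{Q_0,\alpha_0}$. A tangent vector at a point $(0,x)$ with $x\neq0$ is a pair $(\dot\alpha,\dot x)$. Here $\dot x$ is a class with values in $\h_x$ which satisfies the conditions $\cL_v$ on $S\cup Q_0$, and
\[
\dot x(\tau_w)=\dot\alpha_w\,x(\phi_w)\qquad(w\in Q).
\]
A class $y\in\Sel_x^\perp$ is unramified at $Q$. So global reciprocity for $\dot x\cup y$ gives
\[
\sum_{w\in Q}\kappa_w\,\dot\alpha_w\,b_{\phi_w}(x,y)=0,
\]
with nonzero constants $\kappa_w$. By \eqref{inj}, this confines $\dot\alpha$ to a subspace of codimension $\dim\Sel_x^\perp$. The tangent vectors with $\dot\alpha=0$ form $\Sel_x$. By \eqref{GW},
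\[
\dim T_{(0,x)}\cZ\leq|Q|+e(\h)\leq|Q| .
\]

The weighted projectivization of $\cZ$ is proper over $\A^Q$. Suppose that its image is all of $\A^Q$. Then one of its irreducible components surjects onto $\A^Q$. The cone over this component has dimension at least $|Q|+1$, and contains a point $(0,x)$ with $x\neq0$. This contradicts the bound on the tangent space. So the image is a proper closed subset.
\end{proof}

\begin{cor}\label{trivial}
Assume that $\h_1$ is irreducible, that $[\h_1,\h_1]=\h_2$, and that $e(\h)\leq0$. Assume that $\h_v\cap\h_2$ is $\h_2$ for $v$ in a set $\Sigma$, and is zero for the other $v\mid\ell$. Finally, assume that every irreducible subquotient $W$ of $\h_2$ satisfies
\[
\sum_{v\in\Sigma}f_v\dim W\leq\sum_{v\mid\infty}\dim W^{c_v=1}.
\]
Then $Z_{Q,\alpha}(\F)=\{0\}$ for some $(Q,\alpha)$, with $|Q|$ bounded independently of $\cF$.
\end{cor}

\begin{proof}
First apply Proposition~\ref{generic}, with $Q_0=\emptyset$, to each Jordan--H\"older factor $W$ of $\h_2$. We place $W$ in degree $2$ and give it the induced local conditions, so that $e(W)\leq0$. The spanning hypothesis holds because $W$ is irreducible. Let $Q_0$ now be the union of the resulting sets, and let $\alpha_0$ be general.

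Then $Z_{Q_0,\alpha_0}(\F)$ contains no nonzero $x$ with $x_1=0$. Indeed, take the smallest step of the Jordan--H\"older filtration which contains the values of such an $x$. By (b), $x$ still satisfies the local conditions as a cocycle with values in this step. Its image in the top factor would be a nonzero solution.

So every nonzero $x\in Z_{Q_0,\alpha_0}(\F)$ has $x_1\neq0$, and $x_1(G_\cF)$ spans $\h_1$. The span of $x(G_\cF)$ is a Lie subalgebra, so it is all of $\h$. Now apply Proposition~\ref{generic} to $\h$.
\end{proof}

\section{Eisenstein congruences}\label{congruences}

We now prove Theorem~\ref{main}. Let $q_1$ be the largest multiple of $\gcd\big(n,\binom n2\big)$ which is at most $q_0$. Thus $q_1=q_0$ in case (1), and $q_1=q_0-\delta$ in case (2).

It suffices to show that $\m$ occurs in no degree $\geq D-q_1$, at any level. The lower bound then follows from Poincar\'e duality and Theorem~\ref{known}(3), since the hypotheses on $\rho_\m$ are stable under duals and twists. So we suppose, for a contradiction, that the top degree $i_1$ of Lemma~\ref{units} satisfies $i_1\geq D-q_1$.

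\subsection{Setup}\label{setup}

Put $k=nd$ and $r=n+k$. Then $\ell>8k>2r+1$. We make four choices in turn.

\emph{The shift.} Choose $i$ with $i_1-n<i\leq i_1$ and $i\equiv D-q_1 \pmod n$. Then $q:=D-i$ satisfies $1\leq q\leq q_1$. We can write
\[
q=\binom n2 s+nb,\qquad 1\leq s\leq s_0,\quad b\in\Z ,
\]
and then $2-n\leq b\leq nd/4$. Let $\Sigma$ consist of $s$ places of degree one above $\ell$. Put $t_v=k-1$ for $v\notin\Sigma$. Since $d\geq n+2$, we have $s\leq b+d-s\leq k$. So we can choose $t_v\in[k+1,2k+1]$ for $v\in\Sigma$ with $\sum_{v\in\Sigma}(t_v-k)=b+d-s$. With $D'=dk(k+1)/2$, formula \eqref{defj} gives
\begin{equation}\label{degrees}
j=ndk+q,\qquad i+D'+j=\tD .
\end{equation}

\emph{The class on $GL_n$.} By Lemma~\ref{units}, there is a nonzero eigenvector $z\in\theta\cup H^{i-1}(X_K,\F)$ for $\pi_0$ and for the Hecke operators, with eigenvalues $\m$. Twist it by a quadratic character which is unramified at $\ell$ and has suitable signs at infinity. We may then assume that $z\in\theta\cup H^{i-1}(X'_K,\F)$. Put $\rho=\rho_\m$.

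The central character of $z$ is $\varepsilon^{n(n-1)/2}\det\rho$, and it is trivial at the infinite places. For odd $n$, Theorem~\ref{known}(2) now shows that $-1$ is an eigenvalue of $\rho(c_v)$ with multiplicity $(n-1)/2$. For even $n$, the multiplicity is $n/2$.

\emph{The class on $Sp_{2k}$.} Let $F_1$ be the normal closure over $\Q$ of the field cut out by $\rho$ and $\mu_\ell$. By Hilbert irreducibility with approximation, there is an elliptic curve $E/\Q$ with good ordinary reduction at $\ell$ and $\Gal(F_1(E[\ell])/F_1)=SL_2(\F_\ell)$. Put
\[
\sigma=\mathrm{Sym}^{2k}E[\ell]\otimes\varepsilon^{-k}:G_F\to SO_{2k+1}(\F).
\]
Then $\rho\otimes\sigma$ is irreducible. For $v\mid\ell$, the ratio of the two characters of $E[\ell]|_{G_{F_v}}$ maps inertia onto $\F_\ell^\times$. So we can choose $\varpi_v$ such that $\sigma(\gamma_v)$ has distinct eigenvalues.

By \cite{CNT}, the $2k$-th symmetric power of $E$ is cuspidal automorphic over $F$. By \cite{Art}, it descends to a cuspidal representation of $Sp_{2k}(\A_F)$. We can take this to be spherical at the places of good reduction, and a discrete series with trivial infinitesimal character at infinity. At $v\mid\ell$ it is an irreducible unramified principal series. Since $E$ is ordinary, it has an Iwahori-fixed vector on which all $U'_{v,b}$ act by units. Reducing modulo $\ell$, we get a level $K'$ and a nonzero eigenvector
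\[
z'\in H^{D'}(Y_{K'},\F)^{\mathrm{ord}}
\]
with Galois representation $\sigma$.

By Chebotarev, we can choose an odd prime $p$, prime to the levels so far, which witnesses that $\rho$ is decomposed generic. Its Frobenius on $E[\ell]$ can be any element with the given determinant. We take it in a nonsplit Cartan subgroup, with ratio of eigenvalues $\mu$ of order at least $(\ell+1)/2$. Then $\mu^a\notin\F_\ell$ for $0<|a|<2k$. So no root of $SO_{2k+1}$ takes the value $p$ on $\sigma(\Frob_v)$, for $v\mid p$.

\emph{A separating character.} Let $\nu>\ell$ be a prime which does not divide $[F_1(E[\ell]):\Q]$. Let $S_0$ be a finite set containing the places above $\ell p$, those dividing the levels, and those where $\rho$ or $E[\ell]$ ramifies. By Grunwald--Wang, there is a character $\psi:G_F\to\F^\times$ of order $\nu$ which is unramified and nontrivial at each place of $S_0$. Let $S$ be the union of $S_0$ and the ramified places of $\psi$. Put
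\[
\rho_+=\rho\otimes\varepsilon^{-k-1}\psi,\qquad \rho_-=\rho_+^\vee,\qquad \overline V=\rho_+\oplus\sigma\oplus\rho_- .
\]
Fix $\gamma_0\in G_F$ which generates a pro-$\nu$ group and has $\psi(\gamma_0)\neq1$. It acts on the three summands by the distinct scalars $\psi(\gamma_0)$, $1$ and $\psi(\gamma_0)^{-1}$.

Let $H$ be the unipotent radical of the stabilizer of $\rho_+$ in $SO(\overline V)$. Its Lie algebra has graded pieces
\[
\h_1=\rho_+\otimes\sigma,\qquad \h_2=\wedge^2\rho_+=[\h_1,\h_1].
\]
Let $\cF_m/F$ be the field cut out by $\rho$, $E[\ell]$, $\psi$ and $\mu_{\ell^{m+1}}$. Its Galois group is the product of $\Z/\nu$ and a group of order prime to $\nu$. So assumptions (a) and (b) of \S\ref{cocycles} hold for $\cF=\cF_m$, for every $m$. The signs computed above give
\begin{equation}\label{signs}
\dim\h^{c_v=1}=\Big(nk+\Big\lfloor\frac n2\Big\rfloor\Big)+\Big\lfloor\frac{(n-1)^2}4\Big\rfloor=nk+\Big\lfloor\frac{n^2}4\Big\rfloor .
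\end{equation}

\subsection{Congruences with cusp forms}

Let $R=\F[T]/(T^{\ell^m})$. Let $\chi:G_F\to1+TR$ be any character of finite order which is trivial on $G_{F_v}$ for all $v\in S$. Twisting $z$ by $\psi\chi$ gives an eigenvector
\[
z_\chi\in\big(\theta\cup H^{i-1}(X'_{K_{\psi\chi}},\F)\big)\otimes_\F R ,
\]
which generates a free $R$-module. Form $\tK$ from $K_{\psi\chi}$ and $K'$ as in \S\ref{ordinary}. We take $\n$ prime to $p$, and supported on $S$ and the ramified places of $\chi$.

By Proposition~\ref{shift}, $\tT$ acts on $z_\chi\otimes z'$ through a homomorphism $\tT\to R$. Its spherical part matches the representation
\begin{equation}\label{eis}
\rho_+\chi\oplus\sigma\oplus\rho_-\chi^{-1}.
\end{equation}
Let $\tm$ be its reduction modulo $T$. The eigenvalues $\bar u_v(\lambda)$ of $U_{v,\lambda}$ at $\tm$ are nonzero and independent of $\chi$. The $\nu$-primary part of $\bar u_v(\lambda_a)$ is $\psi(\gamma_v)^n$.

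Let $\cO$ be a sufficiently large finite unramified extension of $\Z_\ell[\zeta_\ell]$. Put
\[
\cH=H^{\tD}(\tX_{\tK},\cO(\xi))_{\tm},
\]
and let $A\subset\End_\cO(\cH)$ be the $\cO$-algebra generated by the spherical Hecke operators.

\begin{prop}\label{cong}
The module $\cH$ is torsion-free, and the spherical eigenvalues of $z_\chi\otimes z'$ define a homomorphism $A\to R$. In particular, $\cH\neq0$.
\end{prop}

\begin{proof}
We check the hypothesis of Theorem~\ref{vanishing} at $p$. It holds for the roots of $GL_n$ and of $SO_{2k+1}$ by the choice of $p$. The value of any other root has nontrivial $\nu$-primary part, so it is not $p$. Hence $\cH$ is torsion-free, and it surjects onto $H^{\tD}(\partial,\cO(\xi))_{\tm}$, where $\partial$ is the Borel--Serre boundary.

Suppose that $\tm$ occurs on a boundary stratum. By Theorem~\ref{known}(1), each general linear factor of its Levi subgroup contributes a summand $\rho'\oplus\rho'^\vee$ to $\overline V$; cf.~the proof of \cite[Theorem 2.4.2]{ACC}. But $\overline V$ has three distinct irreducible constituents, and $\sigma$ is self-dual. So there is exactly one such factor, and it has size $n$. Therefore $H^*(\partial,\F)_{\tm}=H^*(\partial_P,\F)_{\tm}$.

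The Bockstein of $\cO(\xi)$ for the uniformizer $\zeta_\ell-1$ is $\pm\theta\cup$. So $\theta\cup H^{\tD-1}(\partial,\F)_{\tm}$ lies in the image of $\cH\otimes_\cO\F$. By Proposition~\ref{shift} and \eqref{degrees}, $z_\chi\otimes z'$ lies in a subquotient of this space, tensored with $R$. So any operator which kills $\cH$ has eigenvalue $0$ in $R$.
\end{proof}

\begin{lemma}\label{points}
Let $f$ be a system of eigenvalues of $\tT$ in $\cH\otimes\overline{\Q}_\ell$.
\begin{enumerate}
\item For $v\mid\ell$, the eigenvalues of $\gamma_v$ on $\gr_{\pm a}$ reduce to its eigenvalues on $\rho_\pm$. Its eigenvalues on the other graded pieces reduce to its eigenvalues on $\sigma$, in an order which is independent of $f$ and $\chi$.
\item No constituent of $\trho_f$ is a lift of $\rho_+$.
\item The ring $A$ is reduced.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalues of $\gamma_v$ on $\rho_+$, $\sigma$ and $\rho_-$ have $\nu$-primary parts $\psi(\gamma_v)$, $1$ and $\psi(\gamma_v)^{-1}$. By Proposition~\ref{charzero}, the product of the $n$ residual eigenvalues on $\gr_{\pm a}$ has $\nu$-primary part $\psi(\gamma_v)^{\pm n}$. As $\nu>2n$, they all belong to $\rho_\pm$. The other residual eigenvalues are determined by $\bar u_v$. This proves (1).

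Suppose that a constituent $\rho'$ lifts $\rho_+$. By (1), $\rho'|_{G_{F_v}}\cong\gr_a$ for all $v\mid\ell$. So $\det\rho'$ agrees with $\varepsilon^{h_v(a)}$ on an open subgroup of inertia at $v$. Now $h_v(a)$ is positive for $v\in\Sigma$ and negative for $v\notin\Sigma$, and both kinds of places exist. But a Hodge--Tate character of a totally real field has the same weight at all embeddings. This proves (2).

By (2) and Proposition~\ref{charzero}(2), $\cH\otimes\overline{\Q}_\ell$ lies in the cuspidal cohomology. The spherical Hecke operators act semisimply there, which gives (3).
\end{proof}

Part (1) attaches to each symbol $\beta$ a sum of generalized eigenspaces of $\gamma_v$ in $\overline V$. In the order given by $C_v$, these define a self-dual flag in $\overline V$ which is independent of $\chi$. Let $\h_v\subset\h$ be the subalgebra preserving this flag. It is graded, and $\h_v\cap\h_1$ has dimension $nt_v$. Moreover, $\h_v\cap\h_2$ is $\h_2$ for $v\in\Sigma$ and is zero otherwise. We will see in the next proof that the flag is $G_{F_v}$-stable. By \eqref{defj}, \eqref{degrees} and \eqref{signs},
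\begin{equation}\label{euler}
e(\h)=j-(ndk+q_0)=q-q_0\leq0 .
\end{equation}

\subsection{Ribet's method}

\begin{prop}\label{ribet}
There are a graded $R$-algebra $\cS$ and a normalized cocycle $x:G_F\to H(\cS)$, for the action on $\h_i$ twisted by $\chi^i$, with the following properties.
\begin{enumerate}
\item The coordinates of the $x_i(g)$ lie in $\cS_i$, and they generate $\cS$ over $R$.
\item The cocycle $x$ is unramified outside $S$ and the ramified places of $\chi$.
\item For $v\mid\ell$, the subalgebra $\h_v$ is $G_{F_v}$-stable. Modulo $T$, the restriction $x|_{G_{F_v}}$ is equivalent to a cocycle with values in $\h_v$.
\item For all $h\geq1$, the $R$-module $\cS_{2h}$ has length at least $\ell^m$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{points}, $\cK=A\otimes_\cO\overline{\Q}_\ell$ is a product of copies of $\overline{\Q}_\ell$. The $\trho_f$ combine to an orthogonal representation $\trho$ on a free $\cK$-module $V$. Let $\cE\subset\End_\cK(V)$ be the $A$-algebra generated by its image. It is finite over $\cO$. By Chebotarev, its traces lie in $A$, and they map to the traces of \eqref{eis} in $R$.

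The element $\trho(\gamma_0)$ has order $\nu$. Let $V=V_+\oplus V_0\oplus V_-$ be its eigenspace decomposition. The spaces $V_\pm$ are isotropic and orthogonal to $V_0$. Since $\overline V$ is multiplicity free, $\cE$ is a generalized matrix algebra for this decomposition \cite[Theorem 1.4.4]{BC09}. That is, in suitable bases each block of $\cE$ consists of all matrices with entries in some finite $A$-submodule of $\cK$, equal to $A$ for the diagonal blocks.

The algebra $\cE$ is stable under adjoints. We may thus take dual bases of $V_+$ and $V_-$. By Skolem--Noether, the Gram matrix of $V_0$ lies in $\cK^\times GL_{2k+1}(A)$, and after scaling the basis it lies in $GL_{2k+1}(A)$. The modules of entries then have the form
\[
\begin{pmatrix}A&\cA_1&\cA_2\\ \cA_{-1}&A&\cA_1\\ \cA_{-2}&\cA_{-1}&A\end{pmatrix},\qquad \cA_1^2\subset\cA_2,\quad \cA_{-1}\cA_2\subset\cA_1 .
\]
Let $I=\ker(A\to R)$. Apply \cite[Proposition 1.5.1]{BC09} to $\cE\otimes_AR$, whose trace is a sum of three traces. It shows that $\cA_1\cA_{-1}$ and $\cA_2\cA_{-2}$ lie in $I$, and that the diagonal blocks over $R$ are isomorphic to the summands of \eqref{eis}.

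Consider the graded ring
\[
A\oplus\cA_1\oplus\cA_2\oplus\cA_1\cA_2\oplus\cA_2^2\oplus\cdots .
\]
Divide it by the ideal generated by $\cA_{-1}\cA_2$ in degree $1$, tensor with $R$ over $A$, and call the result $\cS$. The degree $2h$ part of that ideal lies in $I\cA_2^h$, so
\[
\cS_{2h}=\cA_2^h\otimes_AR .
\]
Discarding the blocks below the diagonal defines a ring homomorphism from $\cE$ to block upper triangular matrices over $\cS$. It commutes with adjoints. After a change of bases over $R$, the image of $\trho(g)$ is $x(g)\in H(\cS)$ times the block diagonal matrix \eqref{eis}. This defines the cocycle $x$, and (1) and (2) are clear.

For (3), Lemma~\ref{points}(1) and Hensel's lemma give idempotents $e_\beta\in A[\trho(\gamma_v)]$ which split the filtration of Proposition~\ref{charzero} on every $\trho_f$. So $e_{\beta'}\trho(g)e_\beta=0$ whenever $g\in G_{F_v}$ and $\beta'$ comes after $\beta$. Work over $\cS/T$, and conjugate by an element of $H$ so that $x(\gamma_v)=0$. This is possible because $\gamma_v$ has no fixed vector in $\h$. The $e_\beta$ then become the spectral projectors of $\gamma_v$ on $\overline V$. Thus the image of $G_{F_v}$ preserves our flag. The flag is compatible with the three blocks, so it is preserved by the block diagonal part, and hence also by $x(g)$. This proves (3).

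Finally, suppose that $\cA_2$ has zero image in the factor of $\cK$ given by some $f$. Then so does $\cA_1$. Hence $V_0\oplus V_-$ is a subrepresentation of $\trho_f$, with quotient lifting $\rho_+$. This contradicts Lemma~\ref{points}(2). So $\cA_2^h$ is a faithful $A$-module, and $\Fitt_A(\cA_2^h)=0$. Fitting ideals commute with base change, so $\Fitt_R(\cS_{2h})=0$. A module of length $a$ over $R$ has Fitting ideal $(T^a)$, which gives (4).
\end{proof}

\subsection{Conclusion}

It remains to choose $\chi$.

\begin{lemma}\label{character}
Let $Q$ be a finite set of places outside $S$ which split completely in $\cF_m$, and let $\alpha\in\F^Q$. There is a character $\chi:G_F\to1+TR$ of finite order, trivial on $G_{F_v}$ for $v\in S$, such that
\[
\chi(\phi_w)=1+T,\qquad\chi(\tau_w)=1+\alpha_wT\qquad(w\in Q).
\]
We can arrange that $\psi(\Frob_w)\neq1$ at every other ramified place $w$ of $\chi$.
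\end{lemma}

\begin{proof}
The prescribed values generate a finite group $\Delta$, killed by $\ell^m$. Since $q_w\equiv1\pmod{\ell^m}$, they define local characters. By Poitou--Tate duality, it suffices to find finitely many places $w\notin S\cup Q$, with $\psi(\Frob_w)\neq1$, which detect all classes in $H^1(G_{F,S\cup Q},\Delta^\vee(1))$.

Let $y$ be a cocycle representing a nonzero class. Let $F_2$ be the abelian extension of $F$ cut out by $\psi$ and $\mu_{\ell^m}$. As $\mu_\ell\not\subset F$, the restriction of $y$ to $G_{F_2}$ is nonzero. So $y(g\gamma_0)\neq0$ for some $g\in G_{F_2}$. The element $g\gamma_0$ acts trivially on $\Delta^\vee(1)$, and a place with this Frobenius detects $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Taking $\chi=1$ in the previous two subsections defines the subalgebras $\h_v$ and shows that they are $G_{F_v}$-stable. By \eqref{euler}, and because $\wedge^2\rho$ is not too odd, Corollary~\ref{trivial} applies to $\h$. So for every $m\geq1$ there is a pair $(Q,\alpha)$, with $Q$ completely split in $\cF_m$, such that $Z_{Q,\alpha}(\F)=\{0\}$. The size of $Q$ is bounded independently of $m$.

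Let $h\geq1$, independent of $m$, bound the number of variables in Lemma~\ref{scheme}. The ideal of $Z_{Q,\alpha}$ is generated in weights $1$ and $2$, and its only zero is the origin. So it contains a maximal regular sequence of elements of weight $2$. It follows that
\begin{equation}\label{null}
\F[Z_{Q,\alpha}]_{2h}=0 .
\end{equation}
Also, $\dim\F[Z_Q]_{2h}\leq C$ for a constant $C$ independent of $m$.

Take $\chi$ from Lemma~\ref{character}, and $(\cS,x)$ from Proposition~\ref{ribet}. At a ramified place $w\notin Q$ of $\chi$, a power of $\Frob_w$ is a homothety. So $H^1(F_w,\h_i)=0$, and $x$ is unramified at $w$ modulo $T$. We get a graded surjection $\F[Z_Q]\to\cS/T$. Hence $\cS_{2h}$ is generated over $R$ by at most $C$ elements.

Let $w\in Q$. The group $H(\cS)\rtimes(1+TR)$ is killed by $\ell^{m+1}$, and $q_w\equiv1\pmod{\ell^{m+1}}$. So the images of $\phi_w$ and $\tau_w$ in this group commute. Put
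\[
\Delta_{w,1}=x_1(\tau_w)-\alpha_wx_1(\phi_w),\qquad
\Delta_{w,2}=x_2(\tau_w)-\alpha_w\frac{2+\alpha_wT}{2+T}\,x_2(\phi_w).
\]
The two components of the equation $x(\phi_w\tau_w)=x(\tau_w\phi_w)$ read
\[
T\Delta_{w,1}=0,\qquad
T(2+T)\Delta_{w,2}=-\tfrac12\big(\chi(\phi_w)+\chi(\tau_w)\big)\,[x_1(\phi_w),\Delta_{w,1}].
\]
So the homogeneous ideal $J\subset\cS$ generated by the coordinates of all the $\Delta_{w,i}$ is killed by $T^2$.

Modulo $(T,J)$, the cocycle $x$ satisfies all the conditions defining $Z_{Q,\alpha}$. Thus $\cS/(T,J)$ is a graded quotient of $\F[Z_{Q,\alpha}]$. By \eqref{null} and Nakayama's lemma, $\cS_{2h}\subset J$. So $\cS_{2h}$ is killed by $T^2$, and has length at most $2C$. For $\ell^m>2C$, this contradicts Proposition~\ref{ribet}(4).
\end{proof}

\end{document}
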